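# Complex bounds for $C^{1,1}$ interval maps with critical points of arbitrary real order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Clark, van Strien and Trejo proved eventually universal complex bounds for $C^3$ interval maps whose critical points have integer order. We prove such bounds for $C^{1,1}$ maps, in particular for $C^2$ maps, with critical points of arbitrary real orders greater than one. Both the infinitely renormalizable and the finitely renormalizable persistently recurrent cases are covered, with no restriction on the combinatorics.

## 1. Introduction

### Previous results

Sullivan [Su] proved complex bounds for infinitely renormalizable unimodal maps of bounded type. Arbitrary unimodal combinatorics were treated in [LS, LY, GS], and multimodal maps with critical points of even order in [Sm, Sh, KSS]. The most general result I know of is that of Clark, van Strien and Trejo [CST, Theorems 1.1 and 1.2], for $C^3$ maps with critical points of integer order.

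For non-integer orders, Gorbovickis and Yampolsky [GY] state bounds for renormalizations of analytic unimodal maps, observing that the standard proofs carry over. Levin [Le] recently gave a soft proof of Sullivan's theorem.

### Setting

Let $M$ be a compact interval and $f:M\to M$ a $C^1$ map with finitely many critical points, all interior. Assume that $f'$ is locally Lipschitz away from them, and that near each critical point $c$
$$f=f(c)\pm P_c\circ\varphi_c .$$
Here $\varphi_c$ is a $C^{1,1}$ diffeomorphism vanishing at $c$, and $P_c(x)$ is $|x|^\ell$ (a *turning point*) or $\operatorname{sgn}(x)|x|^\ell$ (an *inflection point*). The order $\ell=\ell_c>1$ is any real number.

Let $f$ be persistently recurrent on $X=\omega(c)$, as in [CST]. We use only two consequences:

- $X$ is a minimal Cantor set containing $c$.
- For each critical puzzle piece, the diffeomorphic pullbacks that meet $X$ have bounded depth.

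Let $b$ be the number of critical points in $X$. If one of them is a turning point, we take $c$ to be a turning point.

We extend $f$ to a complex neighbourhood of $X$. Call a real-symmetric $C^1$ extension of a $C^{1,1}$ diffeomorphism $h$ *admissible* if $\|Dh(z)-h'(x)\|=O(|z-x|)$ for real $x$. One such extension is
$$h(x+iy)=h(x)+\tfrac i2\big(h(x+y)-h(x-y)\big).$$
Holomorphic extensions and the extensions used in [CST] are also admissible.

Put $P_c(re^{it})=r^\ell e^{i\sigma(t)}$. Here $\sigma$ is odd and continuous, satisfies $\sigma(\pi-t)=\mu\pi-\sigma(t)$, equals $\ell t$ on $[0,t_0]$, and is affine on $[t_0,\pi/2]$. The parameters are as follows.

- If $P_c(x)=x^\ell$ with $\ell$ an integer, take $\mu=\ell$ and $t_0=\pi/2$, so that $P_c(z)=z^\ell$.
- Otherwise, if $\ell>2$, take $t_0=\pi/\ell$, with $\mu=4$ at a turning point and $\mu=3$ at an inflection point.
- In the remaining cases we say that $c$ has *low order*. Take $t_0=\pi/(2\ell)$, with $\mu=2$ or $3$ respectively. This case does not occur if $f$ is $C^2$.

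Cover $X$ by finitely many disjoint intervals on which $f$ is a diffeomorphism or has the form above. Extend all the diffeomorphisms admissibly, and call the result $f$ again.

A compact interval $J\ni c$ is *periodic* of period $p$ if $f^p(J)\subset J$ and $J,\dots,f^{p-1}(J)$ have disjoint nonempty interiors. Box mappings and puzzle pieces are as in [CST]. A complex puzzle piece $V$ is *$\rho$-nice* if $\operatorname{mod}(V\setminus\overline W)\ge\rho$ for every return domain $W$ meeting $X$. It is *$\rho$-free* if there are pieces $V^-\Subset V\Subset V^+$ with $X\cap V^+\subset V^-$ and both annuli of modulus at least $\rho$.

**Theorem.** *There are $\rho>0$ and $\kappa<\infty$, depending only on the orders and types of the critical points in $X$, with the following properties.*

**(A)** *Suppose $f$ is infinitely renormalizable at $c$. For every periodic interval $J\ni c$ of sufficiently large period $p$, there are real-symmetric $\kappa$-quasidiscs $J\subset U\Subset V$ such that $f^p:U\to V$ is a branched covering with critical values in $J$, and*
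$$\operatorname{mod}(V\setminus\overline U)\ge\rho,\qquad \operatorname{diam}V\le\kappa|J|.$$

**(B)** *Otherwise, there are puzzle pieces $I_0\supset I_1\supset\cdots$ shrinking to $c$, each a pullback of order at most $\kappa$ of the preceding one, such that the following holds for large $n$. Let $\hat I_n$ be the union of the landing domains to $I_n$ that contain critical points of $X$. The first return map to $\hat I_n$, on its domains meeting $X$, extends by iterates of $f$ to a real-symmetric box mapping $\mathcal U\to\mathcal V$ with $\mathcal V\cap\mathbb R=\hat I_n$. Each branch has at most one critical point, and all components are $\kappa$-quasidiscs. The components of $\mathcal V$ are $\rho$-nice and $\rho$-free.*

*In both cases each branch is a composition of at most $b$ of the maps $P_{c'}$ and at most $b+1$ maps that are $\kappa$-quasiconformal. If $X$ contains no point of low order, the dilatations of the latter tend to $1$ as $p$ or $n$ tends to infinity. If in addition the admissible extensions are holomorphic, these maps are conformal.*

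The new content is the removal of both regularity hypotheses of [CST]: $C^3$ becomes $C^{1,1}$, and integer orders become real orders. When every $P_{c'}$ is a polynomial, we obtain polynomial-like and box mappings with dilatation tending to $1$, as in [CST]. When there are points of low order, we claim only bounded dilatation for the injective factors.

The proof does not use the complex bounds of [CST]. It follows the angle under which a backward orbit sees a real interval. This angle loses a bounded factor in each return. It gains a definite factor whenever the complex orbit is far from the real orbit, compared with the distance to a critical point. So either the angle grows, or the two orbits are close at all but boundedly many times. In the second case, pullbacks of bounded order finish the argument. This count replaces the analysis of jumping times and central cascades in [LY, KSS, CST].

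## 2. Pullback estimates

Enlarging $M$, assume $X\subset\operatorname{int}M$. A *chain* along $x\in X$ is a sequence of open intervals $T_0,\dots,T_s$, where $T_j$ is the component of $f^{-1}(T_{j+1})$ containing $f^j(x)$. Then $T_0$ is a *pullback* of $T_s$ of *depth* $s$. All pullbacks, real or complex, are taken along points of $X$, and a pullback remembers its depth.

An interval is *critical* if it contains a critical point. The *order* of a chain is the number of critical $T_j$ with $j<s$. Its *multiplicity* is the largest number of its elements that share a point.

We need two facts.

**(F1)** An interval meeting $X$ is small if one of its forward images is sufficiently small. This is the standard consequence of the absence of wandering intervals, which holds already for $C^{1+\mathrm{Zygmund}}$ maps with non-flat critical points ([MS, Chapter IV], [SV]).

**(F2)** $X$ has measure zero (cf. [SV]). A proof is included in §3.4.

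We always work at a sufficiently small scale, depending on $f$ and on the parameters already fixed. By (F1), an element of a chain contains at most one critical point, and that point is in $X$. By (F2), all the chains considered lie in a set of arbitrarily small measure $\varepsilon$. A chain is *short* if its total length is at most $C\varepsilon$. Chains of bounded multiplicity are short and have bounded order.

The letter $C$ and the words *bounded*, *definite* and *universal* refer to constants that depend only on the orders and types, and on constants chosen earlier. Constants in $O(\cdot)$ may depend on $f$. We regard $f$ as a composition of *smooth steps* $h$ and *power steps* $P=P_{c'}$.

For $T=(a,a')$ let $\mathbb C_T=\mathbb C\setminus(\mathbb R\setminus T)$. The function $\Lambda_T(z)=\log\frac{z-a}{a'-z}$ maps $\mathbb C_T$ onto a strip. Write $|E|_T$ for the hyperbolic diameter of $E$ in $\mathbb C_T$, with the metric normalized to be $|d\Lambda_T|$ on $T$. For sets $E$ meeting $T$,
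$$|E|_T\text{ is bounded}\iff \operatorname{diam}E\le C\operatorname{dist}(E,\mathbb R\setminus T).\tag{1}$$

Put $u(z,T)=\pi-|\operatorname{Im}\Lambda_T(z)|$. For non-real $z$,
$$u(z,T)=\int_T\Pi(z,x)\,dx,\qquad \Pi(z,x)=\frac{|\operatorname{Im}z|}{|z-x|^2}.$$
The sets $D_\theta(T)=\{u(\cdot,T)>\theta\}$ are Sullivan's Poincaré discs, and $D(T)=D_{\pi/2}(T)$ is the round disc with diameter $T$.

**Lemma 1.** *For a smooth step $h$, $x\in T$ and $z\in\mathbb C_T$:*

1. $\Pi(z,x)\ge e^{-O(|z-x|)}|h'(x)|\,\Pi(hz,hx)$.
2. $\Lambda_{hT}(hz)-\Lambda_{hT}(hx)=\pm(\Lambda_T(z)-\Lambda_T(x))+O(|z-x|)$.
3. *The dilatation of $h$ at $z$ is $1+O(|\operatorname{Im}z|)$.*

*Proof.* Both $(hz-hx)/(z-x)$ and $\operatorname{Im}hz/\operatorname{Im}z$ equal $h'(x)+O(|z-x|)$. This gives the first claim, and the third is immediate.

For the second it suffices to show that the divided differences satisfy $h[a,z]-h[a,x]=O(|z-x|)$ for real $a$. If $|z-a|\ge|x-a|/2$, use the identity
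$$h[a,z]-h[a,x]=\frac{z-x}{z-a}\,\big(h[x,z]-h[a,x]\big).$$
Otherwise both terms equal $h'(a)+O(|z-x|)$. ∎

The error in the second claim does not involve $|T|$. This is what allows us to work with $C^{1,1}$ maps.

The *principal sector* of a point $x>0$ is $\{re^{it}:|\sigma(t)|<\pi\}$; for $x<0$ it is the negative of this set. It lies in a half-plane bounded by $i\mathbb R$. On it $P$ is the holomorphic power, except at the *exceptional* points, whose angle with $\mathbb R$ exceeds $t_0$. These exist only for low orders. We have
$$|Pw-Pw'|\le C|w-w'|\max(|w|,|w'|)^{\ell-1},\qquad |\operatorname{Im}Pw|\le C|w|^{\ell-1}|\operatorname{Im}w|.\tag{2}$$
The first inequality can be reversed if $w'=0$, or if $w$ and $w'$ lie in the same closed upper or lower half of a principal sector.

**Lemma 2.** *Let $T'$ be a real component of $P^{-1}(T)$, and let $d=\sup_{T'}|x|$. If $0\in T$, assume $\operatorname{dist}(0,\partial T)\ge|T|/C$.*

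1. *If $w$ is in the principal sector of $x$, then $\Pi(w,x)\ge\lambda|P'(x)|\Pi(Pw,Px)$ with $\lambda=1$. If also $|w-x|\ge\eta|x|$, one can take $\lambda=\lambda(\eta)>1$.*
2. *If $0\in T$, then $u(w,T')\ge u(Pw,T)/C$ for all $w$.*
3. *If $|w|\ge Cd$, then $u(w,T')\ge C^{-1}(|w|/d)^{\ell-1}u(Pw,T)$.*

*Proof.* For the first claim, take $x=1$ and $w=e^{s+it}$ with $t>0$. Then
$$\Pi(w,1)=\frac{\sin t}{2(\cosh s-\cos t)}=\frac{\sin t}{4\big(\sinh^2\frac s2+\sin^2\frac t2\big)}.$$
Hence $\Pi(w,1)/(\ell\,\Pi(w^\ell,1))$ is the mean, with weights $\sinh^2\frac s2$ and $\sin^2\frac t2$, of
$$\frac{\ell\sin t}{\sin\ell t}\left(\frac{\sinh(\ell s/2)}{\ell\sinh(s/2)}\right)^2\quad\text{and}\quad\frac{\tan(\ell t/2)}{\ell\tan(t/2)}.$$
Each of the three quotients increases strictly from $1$ as $t$ or $|s|$ increases. This proves the claim when $Pw=w^\ell$. At an exceptional point $\pi/2\le\ell t\le\sigma(t)<\pi$, so $\Pi(Pw,1)\le\Pi(w^\ell,1)$.

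For the second claim, assume by symmetry that $|T|=1$ and $0<t\le\pi/2$. If $\sigma(t)\le\pi/2$, then $\operatorname{Re}Pw\ge0$. The part $T\cap(0,\infty)$ then carries a definite share of $u(Pw,T)$, and we integrate the first claim. Otherwise $t$ is definite, so $u(w,T')\ge C^{-1}\min(1,|w|^{-1})$, while $u(Pw,T)\le C\min(1,|w|^{-\ell})$.

For the third, $u(w,T')\asymp|T'||\operatorname{Im}w|/|w|^2$, and similarly for $u(Pw,T)$. Use $|T|\le C|T'|d^{\ell-1}$ and (2). ∎

In the next two lemmas $(Q_j)_{j=0}^s$ is a chain, and $K_j\subset Q_j$ are intervals with $f(K_j)\subset K_{j+1}$.

**Lemma 3.** *Suppose the chain has order at most $N$, at most $e$ of the $K_j$ with $j<s$ are critical, and $\sum|K_j|$ is small. Then*
$$|K_0|_{Q_0}\le2^e\big(|K_s|_{Q_s}+C(N+1)\big).$$

*Proof.* A smooth step changes the length by $O(|K_j|)$. Pulling back by a non-critical power step does not increase it, by the Schwarz lemma.

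At a critical step, consider $[x,y]\subset[0,a')$ inside $(-a,a')$. Its length is
$$\log\frac{a+y}{a+x}+\log\frac{a'-x}{a'-y}.$$
The second term exceeds the corresponding term for the image by at most $C$. So does the first at an inflection point. At a turning point $a=a'$, and the first term is at most $\log2$. Finally, split an interval containing $0$ into two such intervals. ∎

**Lemma 4 (transfer).** *Let $f(z_j)=z_{j+1}$ and $E_j=K_j\cup\{z_j\}$, with $\sum\operatorname{diam}E_j$ small. Suppose that:*

- *at every power step, either $K_j$ is critical or $z_j$ is in the principal sector of $K_j$;*
- *there are at most $N$ times at which $Q_j$ is critical or $z_j$ is exceptional.*

*If $|E_s|_{Q_s}\le A$, then $|E_0|_{Q_0}\le C(A,N)$.*

*Proof.* While the diameter stays bounded, a smooth step changes it by $O(\operatorname{diam}E_j)$, by Lemma 1. All but $N$ of the power steps are handled by the Schwarz lemma.

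At one of the others, work in the coordinate $\varphi_{c'}$. Take $w,w'\in E_j$ and $y\in\mathbb R\setminus Q_j$. By (1), it suffices to show $|w-w'|\le C|w-y|$. We may assume $Py\notin Q_{j+1}$: if $Q_j$ is non-critical and $y$ lies on the other side of $0$, replace $y$ by $0$. Then $|Pw-Pw'|\le C|Pw-Py|$.

If $0\notin K_j$, then (2) and its reverse give
$$|w-w'|\max(|w|,|w'|)^{\ell-1}\le C|w-y|\max(|w|,|y|)^{\ell-1}.$$
Either $|w-w'|\le|w-y|$ or $|y|\le3\max(|w|,|w'|)$, and the claim follows.

If $0\in K_j$, the same argument with one point equal to $0$ gives $|w|\le C|w-y|$ and $|w'|\le C|y|$. These again suffice. ∎

Call a chain $(T_j)$ *tame* if it lies inside a short chain $(Q_j)$ of bounded order with $|T_s|_{Q_s}\le C$.

**Lemma 5.** *Let $(T_j)$ be tame, let $g=f^i$ with $j+i\le s$, and let $A\subset T_j$ be an interval. Then*
$$\sup_A|g'|\le C|g(A)|/|A|.\tag{3}$$
*Suppose also that $|g(A)|\le C|A|$ and that $e\in A$ is a critical point of $g$. If $g(A)\subset A$, or if $\operatorname{dist}(e,\partial A)\ge|A|/C$, then*
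$$|g(e)-e|\ge|A|/C.\tag{4}$$

*Proof.* By Lemma 3, every $|T_j|_{Q_j}$ is bounded. Between critical times of $(Q_j)$, cross-ratios are contracted by at most a bounded factor. By the real Koebe principle [MS, Chapter IV], $g$ is a composition of boundedly many power maps and diffeomorphisms of bounded distortion.

This gives (3). It also gives $|g'|\le\frac12$ on a definite neighbourhood of $e$ in $A$. If (4) failed, that neighbourhood would be contracted into itself. Then $g(e)\in X$ would be attracted to a periodic orbit, which is impossible. ∎

Call a chain *good* if it is tame and, for each critical $T_j$, the critical value is at distance at least $|T_{j+1}|/C$ from $\partial T_{j+1}$. By (3), a tame chain is good if its critical points are mapped at time $s$ to points at a definite distance from $\partial T_s$.

**Lemma 6.** *Fix $\theta\in(0,\pi/2]$. Let $(T_j)$ be a good chain, at a small scale depending on $\theta$. Let $W_j$ be the pullbacks of $D_\theta(T_s)$. For $z_0\in W_0$ and $z_j=f^j(z_0)$,*
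$$u(z_0,T_0)\ge C^{-1}u(z_s,T_s)\prod_{j<s}\lambda_j,\qquad\lambda_j\ge1,\tag{5}$$
*with $C$ independent of $\theta$. At a power step near $c'$, put $d_j=\sup_{T_j}|x-c'|$. Then:*

- $\lambda_j\ge C^{-1}(|z_j-c'|/d_j)^{\ell-1}$.
- *$\lambda_j\ge\lambda(\eta)>1$ if $T_j$ is non-critical and either $\operatorname{dist}(z_j,T_j)\ge\eta d_j$ or $z_j$ is exceptional.*

*In particular $W_j\subset D_{\theta/C}(T_j)$. The maps between consecutive critical power steps are $C(\theta)$-quasiconformal. Their dilatation is $1+O(\varepsilon/\theta)$ if there are no points of low order.*

*Proof.* Use backward induction, integrating Lemmas 1 and 2 over $T_j$. At a non-critical power step, $W_j$ lies in the principal sector. Only the critical steps lose a constant factor. Hence $\operatorname{diam}W_j\le C|T_j|/\theta$, and the smooth steps together lose only $e^{O(\varepsilon/\theta)}\le2$. This closes the induction.

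The smooth steps also contribute $e^{O(\varepsilon/\theta)}$ to the dilatation. Since $u\le\pi$, (5) bounds the number of exceptional non-critical steps on each orbit in terms of $\theta$. ∎

## 3. Real bounds

A *level* consists of intervals $T^-\subset T\subset T^+$ and a set $X_T$, open and closed in $X$, with $c\in X_T\subset T^-$, such that:

- **(L1)** $|T|_{T^+}\le C$ and $\operatorname{dist}(T^-,\partial T)\ge|T|/C$.
- **(L2)** The pullback of $T$ along a first return to $X_T$ lies in $T^-$.
- **(L3)** The chain of $T$ along a bounded number of returns is good.

Write $r(T)$ and $\hat r(T)$ for the least and greatest first return times to $X_T$.

### 3.1. Periodic levels

Call $p$ a *period* if $X$ splits into cyclically permuted sets $X_0\ni c,\dots,X_{p-1}$ whose convex hulls $Z_j$ are disjoint and satisfy $f(Z_j)=Z_{j+1}$. Indices are taken mod $p$. Such decompositions refine one another.

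A periodic interval $J$ of large period gives one. Indeed, its images are small by (F1), and their common endpoints form a finite invariant set, which misses $X$. When periods exist, $c$ is a turning point, since $f^p|Z_0$ cannot be monotone.

Let $S_j^m$ be the largest open interval $S\supset Z_j$ such that, for $0\le i<m$, every critical point in $f^i(S)$ lies in $Z_{j+i}$. Note that $J\subset S_0^m$ for every $m$.

**Lemma 7.** *Let $p$ be large. The interval $S_j^p$ contains no $Z_i$ other than $Z_j$. For $m\ge2p$, $S_j^{m+1}$ is the pullback of $S_{j+1}^m$. The data $T=S_0^{2p}$, $T^-=S_0^{3p}$ and $X_T=X_0$, with a suitable $T^+$, form a level.*

*Proof.* Every $Z_i$ covers $c$ in fewer than $p$ steps, which gives the first claim. So the family $(S_j^p)$ has multiplicity at most $3$. Its shortest member is therefore small, and by (F1) so is every $S_j^{2p}$.

Put $F=f^p$. If the second claim fails, an endpoint of $S_j^{m+1}$ is a critical point $c'\in X_i$ with $i\ne j$. Say $c'$ is to the right of $Z_j$. Then so is its whole $F$-orbit. On $[\min Z_j,c']$ the interior turning values of $F$ lie in $Z_j$, so $F$ is increasing on the part mapped to the right of $Z_j$. If $F(c')\le c'$, the orbit of $c'$ converges to a periodic orbit, which is impossible. If $F(c')>c'$, then $c'\in F(S_j^{m+1})$, contrary to the definition.

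Next we use the smallest interval argument. Let $S_j^p$, with $0<j\le p$, be the shortest member, and let $B$ be the concentric interval three times as long. If $Z_i$ is not extreme among the hulls contained in $B$, then $S_i^p\subset B$. Thus $B$ contains at most $11$ hulls, and so does each pullback of $B$. Any $p$ consecutive pullbacks therefore have bounded multiplicity. Let $T^+\supset Z_0$ be the pullback of $B$ by $f^j$. Since $f^j(T)\subset S_j^p$, Lemma 3 gives $|T|_{T^+}\le C$.

Both $T$ and $T^-$ are symmetric in the coordinate $\varphi_c$. Suppose $|T\setminus T^-|=\eta|T|$ with $\eta$ small. Choose a definite enlargement $A$ of $T$ with $|A|\le2|T|$ and $|A|_{T^+}\le C$, and let $A'$ be its pullback by $F$. By (3), $|F'|\le C$ on $A'$. Hence $A'$ contains a definite neighbourhood of $T$.

The endpoint $e=F(\partial T^-)$ of $T$ satisfies $|F(e)-e|\le C\eta|T|$. By maximality of $T$, one of $e$ and $F(e)$ is a critical point of $F$. That point is moved by at most $C\eta|T|$, so (4) bounds $\eta$ from below. This proves (L1). Properties (L2) and (L3) follow, since all critical values at the end of a chain lie in $Z_0$. ∎

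### 3.2. Nests

An open interval $I$ is *nice* if the forward orbit of $\partial I$ misses $I$. If two pullbacks of $I$ meet, the deeper one is contained in the other. First entry chains are disjoint. Put $X_I=X\cap I$.

Call $I$ *terminating* if only one return domain meets $X$. Its return time is then a period. So in case (B) no small nice interval around $c$ is terminating.

We use two simple facts.

*Free pairs pull back.* If $A\subset B$ are intervals with $X\cap B\subset A$, then the preimage of $A$ in a pullback $B'$ of $B$ is an interval containing $X\cap B'$. This holds because all critical values lie in $X$.

*Depth is bounded by return time.* A pullback $B\ni c$ of a nice interval, of order at most $\Delta$, satisfies
$$\operatorname{depth}B\le\Delta\, r(B).\tag{6}$$
Indeed, the elements of its chain at the multiples of $r(B)$ increase, so they all contain $c$.

A *nest* is a finite or infinite sequence of small non-terminating nice intervals $I_n\ni c$ with the following property. There are pullbacks $I_{n+1}^-\subset I_{n+1}\subset I_{n+1}^+$ of $I_n$, of strictly decreasing depths and of order at most a universal $\Delta$, such that
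$$X\cap I_{n+1}^+\subset I_{n+1}^-,\qquad r(I_{n+1})\ge2\hat r(I_n).$$
Write $r_n=r(I_n)$ and $\hat r_n=\hat r(I_n)$. Let $p_n$ be the depth of $I_{n+1}$ over $I_n$, so that $r_n\le p_n\le\Delta r_{n+1}$.

For $n\ge1$, every return domain of $I_n$ or $I_n^+$ that meets $X$ lies in $I_n^-$. Otherwise it would contain $I_n^-$, and $I_n$ would be terminating.

**Lemma 8.** *A small puzzle piece $I\ni c$ has a pullback $I'\ni c$ of bounded order which either is terminating or can follow $I$ in a nest. In the latter case the chain of $I'^-$ can be taken to have bounded multiplicity.*

*Proof.* We first prove the following, adapting [KSS, Lemma 8.2].

$(*)$ There are pullbacks $c\in A\subset B$ of $I$, with $A$ strictly deeper and $X\cap B\subset A$, such that $B$ has bounded order and the chain of $A$ has bounded multiplicity.

Call a family of disjoint critical pullbacks of $I$ *strict* if no non-initial element of the chain of a member meets a member while being at least as deep. The family $\{I\}$ is strict. The union $E$ of a strict family is nice, and each return domain to $E$ is strictly deeper than the member containing it. Call the critical return domains *central*.

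Suppose a critical point $c'\in X\setminus E$ first enters $E$ in a non-central domain $R$. Replace the family by its central domains together with the pullback $R'\ni c'$ of $R$. The new family is strict. Indeed, a non-initial element of one of its chains is disjoint from $E$, or is $R$, or belongs to the chain of an old member. None of these meets a central domain while being as deep. If one met $R'$ while being as deep, a later element would do the same to $R$. That later element must be $R$ itself, and then the original element is $R'$, which is initial.

After fewer than $b$ replacements, every critical point of $X\setminus E$ first enters $E$ in a central domain. The chains of the members have bounded multiplicity.

Consider pullbacks of members whose chains avoid the central domains before reaching that member. They have order at most $b$, and their critical elements occur after the last earlier visit to $E$. By persistent recurrence they have bounded depth. Choose a deepest one, $B_0$.

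Every point of $X\cap B_0$ is mapped into the central domain of the final member, since otherwise there would be a deeper such pullback. So are the critical values. The preimage $A_0\subset B_0$ of that central domain is therefore an interval, and it is a landing domain to the central domain. Pulling $A_0\subset B_0$ back along the first landing of $c$ in $B_0$ proves $(*)$.

If $I$ is non-terminating, choose a return domain not containing $c$, meeting $X$, and with the longest return time among these. Let $\Gamma I$ be its first entry domain containing $c$. The chain of $\Gamma I$ has multiplicity at most $3$ and contains $c$ only at its ends. Hence $r(\Gamma I)\ge r(I)+\hat r(I)$.

If $I$ or $\Gamma I$ is terminating, we are done. Otherwise $r(\Gamma^2I)\ge2\hat r(I)$. Apply $(*)$ to $\Gamma^2I$ to get $A\subset B$, and then to $A$ to get $I'^-\subset I'$. Let $I'^+\supset I'$ be the corresponding pullback of $B$. ∎

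From now on nests are built by Lemma 8. Let $w_n<\infty$ be the hyperbolic length in $I_n$ of the convex hull of $X\cap I_n$. The next lemma is an elementary real analogue of the self-improvement of moduli in [KL, KS].

**Lemma 9.** *There is a universal $L$ with*
$$w_{k+L}\le|I^-_{k+L}|_{I_{k+L}}\le\tfrac12w_k+C .$$
*In an infinite nest, therefore, $|I_n^-|_{I_n}\le C$ for all large $n$.*

*Proof.* Fix an integer $v$ with $2^v\ge2\Delta+1$. Put $n+1=k+L$, $n'=n-v$ and $\tau_i=p_n+\dots+p_i$.

The depth of $I_{n+1}^-$ over $I_n$ is $p_n+s$, with $s\ge r_n\ge(2\Delta+1)r_{n'}$. Let $K_t$, for $0\le t\le\tau_{n'}+s$, be its chain as a pullback of $I_{n'}$. Then
$$K_t\cap K_{t'}=\emptyset\quad\text{if }0<t'-t<r_{n'}.\tag{7}$$
Otherwise $K_t\subset K_{t'}$, and pushing forward gives a return to $I_{n'}$ in time $t'-t$.

Since $\tau_k-\tau_{n'}\le2\Delta r_{n'}$, the window $[\tau_k,\tau_k+r_{n'})$ lies in the range of the chain. It contains the first $m=2^{n'-k}$ visits of $c$ to $I_k$ from time $\tau_k$ on. The corresponding $K_t$ are disjoint subintervals of $I_k$. All but two lie in the hull of $X\cap I_k$. So for one of these times $t$,
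$$|K_t|_{I_k}\le w_k/(m-2).$$

Pull $I_k$ back from time $t$ to time $0$. The result lies in $I_{n+1}$, and the order is at most $L\Delta+mb$. We apply Lemma 3 to the intervals $f^j(I_{n+1}^-)\subset K_j$. Before time $\tau_k$ they run inside the chains of $I_{n+1}^-,\dots,I_{k+1}^-$, and afterwards they are disjoint. Their total length is therefore small.

At most $(v+1)\Delta$ of them are critical before time $\tau_{n'}$. By (7), at most $(2\Delta+1)b$ are critical afterwards. The sum $e$ of these two numbers does not depend on $L$. Thus
$$|I_{n+1}^-|_{I_{n+1}}\le\frac{2^ew_k}{m-2}+C(L),$$
and it remains to take $L$ large. ∎

**Lemma 10.** *Suppose $|I_n^-|_{I_n}\le C$ for $n\ge n_1$. Then $I_n$ is a level for all large $n$, and for all $n>n_1$ if $c$ is a turning point. Moreover, every chain of bounded order ending at such a level is good.*

*Proof.* Let $Q$ be nice, and suppose its return domains meeting $X$ lie in an interval $Q^-$ with $|Q^-|_Q\le C$. We claim that every chain $(Q_j)$ of bounded order ending at $Q$ is short.

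Let $Q_j^-\subset Q_j$ be the preimage of $Q^-$. If $i<j$ and $Q_i$ meets $Q_j$, then $Q_i\subset Q_j^-$. So the sets $Q_j\setminus Q_j^-$ are disjoint. If $\sum_{j>i}|Q_j|\le C\varepsilon$, then $\sum_{j\ge i}|Q_j|$ is small. Lemma 3 gives $|Q_j|\le C|Q_j\setminus Q_j^-|$ for $j\ge i$, and hence $\sum_{j\ge i}|Q_j|\le C\varepsilon$. The claim follows by backward induction.

Apply this to $Q=I_{n-1}$. The chain of $I_n^+$ takes $I_n$ into $I_{n-1}^-$, so Lemma 3 gives $|I_n|_{I_n^+}\le C$. Now apply it to $Q=I_n^+$, whose chains have the same critical points as those of $I_n$. It follows that chains of bounded order ending at $I_n$ are tame.

Let $\eta_n=\operatorname{dist}(c,\partial I_n)/|I_n|$. This is comparable to $\operatorname{dist}(I_n^-,\partial I_n)/|I_n|$. At a turning point $\eta_n$ is close to $\frac12$. In general, (3) applied to $f^{p_n-1}$, followed by the root at $c$, gives $\eta_{n+1}\ge\eta_n^{1/\ell}/C$. So $\eta_n$ is eventually definite. The remaining assertions follow. ∎

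### 3.3. Between two periods

Let $p<p'$ be consecutive large periods with $p'>(4b+4)p$. Let $Q$ be the level of period $p$, and rescale so that $Z=Z_0$ has length $1$. Put $G=f^p$ and $g=G^2$. Choose a fixed point $\alpha\in Z$ of $G$, and let $Q_\pm$ be the components of $Q\setminus\{\alpha\}$. We describe the right side $Q_+$; the left side is symmetric.

We have $g'(\alpha)>0$. Suppose $g$ is increasing on $[\alpha,x]$, where $x>\alpha$ and $g(x)\in X$. Then $g(x)>x$, since otherwise the orbit of $x$ converges. So $g$ has a critical point in $Z$ to the right of $\alpha$. Let $e_0$ be the nearest one. By (3) and (4),
$$|g'|\le C\ \text{ on }Z,\qquad g(e_0)-e_0\ge1/C.$$
Define $e_{i+1}\in(\alpha,e_i)$ by $g(e_{i+1})=e_i$. Then $e_i-\alpha\ge1/C(i)$.

Let $Y\ni c$ be the pullback by $G$ of the half $Q_\pm$ containing $G(c)$. It is symmetric and misses $\alpha$, so $f(\overline Y)\subset Z_1$ and $G(\partial Y)=\alpha$. It is nice: if $f^i(\partial Y)$ meets $Y$, then $Z_{i+1}$ meets $Z_1$, so $p$ divides $i$ and the point is $\alpha\notin Y$.

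Build a nest from $I_0=Y$. Every pullback of $Y$ contains each hull of period $p'$ that it meets. This gives the finiteness used in Lemma 8, and it shows $\hat r_n\le p'$. So the construction stops at a terminating interval $I^*$, possibly $Y$ itself. Since $X\cap Y\subsetneq X_0$ and the periods are consecutive, $X\cap I^*$ is the part containing $c$ of the decomposition of period $p'$.

**Lemma 11.** *In this nest, $I_n$ is a level for every $n\ge n_0$, where $n_0$ is universal.*

*Proof.* Use the notation of the proof of Lemma 9, with $k=0$ and any $n\ge v+2$. Then $r_{n'}\ge4p$. By (7), the interval $K=f^{\tau_0+p}(I_{n+1}^-)\subset Z$ is disjoint from $g(K)$.

Say $K\subset Q_+$, with endpoints $\alpha+s<\alpha+t$. If $\alpha+s\ge e_0$, then $s$ is definite. Otherwise $K$ contains $e_0$ or a point of $X\cap(\alpha,e_0)$. Then $g(K)$ lies to the right of $K$, and $t\le Cs$. In both cases $|K|_{Q_+}\le C$.

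Lemma 3 gives $|I_{n+1}^-|_{I_{n+1}}\le C(n)$. Use this for $L$ consecutive values of $n$, and then apply Lemmas 9 and 10. ∎

### 3.4. Proof of (F2)

Lemmas 7 and 9 involve only families of bounded multiplicity. Without (F2) they still hold, with additive and distortion constants depending on $f$. We use this to show that no $x\in X$ is a density point.

In case (B), the $w_n$ are bounded. By Lemma 3, $X$ occupies an interval of bounded hyperbolic length in the landing domain of $x$ to $I_n$. These domains shrink to $x$.

In case (A), let $T$ be a periodic level. The set $f^p(T)$ misses one side of $Z_0$. Points of $X$ do not change side under $f^p$, so that side of $T\setminus T^-$ misses $X$. Apply this at the first hull containing a turning point that the orbit of $x$ meets. Pulling back monotonically to $x$, and using (3), gives a gap of fixed relative size in an arbitrarily small neighbourhood of $x$. ∎

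## 4. The main estimate

List the levels in order. In case (B) they are the $I_n$ with $n$ large, and all of them are called *targets*. In case (A) they are the periodic levels, with those of Lemma 11 inserted, and the targets are the periodic ones. If $Q'$ comes at least two places after $Q$ in the list, then $r(Q')\ge2\hat r(Q)$.

**Proposition 12.** *There are universal $m$ and $\theta_0\in(0,\pi/2)$ with the following property. For each $\theta\in(0,\pi/2]$ and every sufficiently deep target $T$, the pullback of $D_\theta(T)$ along $m$ returns of a point $x\in X_T$ lies in $D_{\min(\theta_0,2\theta)}(T)$.*

*Proof.* Let $z_0$ lie in the pullback, with $u(z_0,T)\le2\theta$. We show that $|\{z_0,x\}|_T$ is bounded independently of $\theta$. This suffices.

Write $x_j=f^j(x)$ and $z_j=f^j(z_0)$. Let $t\ge m\,r(T)$ be the time of the $m$-th return. For $j<t$, let $T_j\ni x_j$ be the pullback of $T$ from the next return.

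**Step 1: counting gains.** Apply (5) to each return. This gives $\prod_{j<t}\lambda_j\le2C^m$. Fix $\eta$ such that $\operatorname{dist}(Q^-,\partial Q)\ge2\eta|Q|$ for all levels $Q$. There are then $R$ and $N$, depending on $m$ but not on $\theta$, such that:

- (a) $|z_j-c|\le Rd_j$ at every power step near $c$.
- (b) At all but $N$ of the power steps, $T_j$ is non-critical, $z_j$ is not exceptional, and $\operatorname{dist}(z_j,T_j)<\eta d_j$.

Moreover, $\sum(|z_j-x_j|+|T_j|)$ is arbitrarily small when $T$ is deep.

From now on, bounds on diameters may depend on $m$. The bounds on elapsed times will not, and this will allow us to choose $m$.

Choose a level $Q$, a bounded number of places before $T$, with
$$(N+2m+1)\,\hat r(Q)\le r(T).$$
Consider the visits $x_j\in X_Q$. In case (B) we always have $T_j\subset Q^-$. In case (A), write $Z_j$ and $S_j^i$ for the intervals of the target's cycle. By Lemma 7, $T_j\subset Q^-$ unless $Z_j$ is extreme in the hull of $X_Q$. That happens at most $2m$ times.

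So, among any $N+2m+1$ consecutive visits before time $t$, there is one with
$$\operatorname{dist}(z_j,Q^-)\le\eta|Q|,\qquad\text{and hence}\qquad|\{z_j\}\cup Q^-|_Q\le C.\tag{8}$$

**Step 2: case (B).** Here $T$ is a pullback of $Q$ of bounded order and of depth $q\le2\Delta r(T)$. Take $m=2\Delta+2$. There is a visit $s\in[q,q+r(T)]$ satisfying (8), boundedly many returns after $q$.

The chain $(Q_j)$ of $Q$ from time $s$ to time $0$ has bounded order, so it is short. Also $Q_0\subset T$, and $T_j\subset Q_j$ by comparison of depths. Let $K_j\subset Q_j$ be the preimage of $Q^-$. It contains every critical point of $T_j$. Lemma 4 now bounds $|\{z_0,x\}|_T$.

**Step 3: case (A), reduction.** Put $E_j=Z_j\cup\{z_j\}$. If $Z_j$ is non-critical, so is $T_j$. Hence Lemma 4 applies to the $E_j$ along any chain of bounded order containing the $Z_j$.

Say that a level $Q$ is *controlled up to time $s$* if $|E_j|_Q$ is bounded at all visits $j\le s$ to $X_Q$. By (8) and Lemma 4, the chosen level is controlled up to time $t-2r(T)$. We will prove:

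$(**)$ If a level in the list between the chosen level and $T$ is controlled up to time $s$, then the next periodic level $Q'$, of period $p'$, is controlled up to time $s-C_1p'$. Here $C_1$ does not depend on $m$.

Periods at least double, so the total loss of time is at most $2C_1r(T)$. With $m\ge2C_1+2$, the target is then controlled at time $0$, as required.

**Step 4: a cone estimate.** Let $Q$ be a periodic level of period $p$, and let $x_j\in X_Q$. Let $\nu$ be bounded, and suppose $Q$ is controlled up to time $j+(\nu+1)p$. We claim that
$$\operatorname{dist}(z_j,S_j^{\nu p})\le C|\operatorname{Im}z_j|.\tag{9}$$

Put $s=j+\nu p$, and let $Q_i^-\subset Q_i$ be the pullbacks of $Q^-\subset Q$ from time $s$. We have $z_{s+p}\in D_{1/C}(Q)$, and the chain of $Q$ is critical whenever $T_i$ is. So Lemma 6 gives $z_i\in D_{1/C}(Q_i^-)$ for $j\le i\le s$.

Set $A_s=Q^-$. Let $A_i$ be the component containing $Z_i$ of $f^{-1}(A_{i+1})$, after the critical points outside $Z_i$ have been removed. Then $A_j\subset S_j^{\nu p}$. We prove $\operatorname{dist}(z_i,A_i)\le C|\operatorname{Im}z_i|$ backwards. It is clear for $i=s$.

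Between critical times of $(Q_i)$, the inverse branches are real-symmetric and uniformly quasiconformal on a larger Poincaré disc over $Q_i$. They are therefore uniformly quasisymmetric on $D_{1/C}(Q_i^-)$. So they preserve, up to a constant, inequalities of the form $|z-y|\le C|z-\bar z|$.

At a critical step, work in the coordinate $\varphi_{c'}$ and write $w=z_i$. Take $y\in\overline{A_{i+1}}$ with $|Pw-y|\le C|\operatorname{Im}Pw|$. By symmetry, assume that $\operatorname{Re}w\ge0$ and that $Z_i$ meets $[0,\infty)$. Then $y'=\max(y,0)^{1/\ell}$ lies in $\overline{A_i}$.

- If $|\sigma(\arg w)|\le\pi/2$, then $|Pw-Py'|\le|Pw-y|$. By (2) and its reverse, $|w-y'|\le C|\operatorname{Im}w|$.
- Otherwise $|w|+y'\le C|w|\le C|\operatorname{Im}w|$.

There are boundedly many critical steps, so (9) follows.

**Step 5: small ratio of periods.** Let $Q$ be periodic, with $p'\le(4b+4)p$, and let $x_j\in X_{Q'}$. The definition of the intervals $S$ gives $S_j^{3p'}\subset Q'^-$ and $T_j\subset Q'$. Use (9) with $\nu p=3p'$, together with (a):
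$$\operatorname{dist}(z_j,Q'^-)\le C|\operatorname{Im}z_j|,\qquad|z_j-c|\le R|Q'|.$$
By (L1) and (1), $|E_j|_{Q'}$ is bounded. This proves $(**)$ in this case.

**Step 6: large ratio of periods.** Let $Q$ be periodic, with $p'>(4b+4)p$, and use the notation of §3.3. We first show that, at the cost of time $3p'$, the diameter $|E_j|_{Q_\pm}$ is bounded at all visits to $X_Q$. Say $Z_j\subset Q_+$.

We have $\operatorname{diam}E_j\le C$. Indeed, one of $Z_j,Z_{j+p},Z_{j+2p}$ is not extreme in $Z$. So $G^i(T_j\cup Z)=Z$ for some $i\le2$. By (3), $|T_j\cup Z|\le C$, and (a) applies.

Take $\nu=4b+4$. The points $e_0,\dots,e_{2b+1}$ hit critical points at distinct times less than $\nu p<p'$. The target's hulls are critical at no more than $b$ of these times. So $S_j^{\nu p}$ contains at most $b$ of the points.

Suppose first that $Z_j\not\subset(\alpha,e_{b+1})$. Then $S_j^{\nu p}$ lies to the right of $e_{2b+1}$. By (9), $E_j$ is at a definite distance from $(-\infty,\alpha]$, so $|E_j|_{Q_+}\le C$. If also $Z_j\subset(\alpha,e_b)$, then $S_j^{\nu p}$ lies to the left of $e_0$, and
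$$|E_j|_{(\alpha,\,g(e_0))}\le C.\tag{10}$$

Suppose now that $Z_j\subset(\alpha,e_{b+1})$. Let $i$ be least with $g^i(Z_j)\not\subset(\alpha,e_{b+1})$. Then $i\le p'/p$. Otherwise $x_j<g(x_j)<g^{p'/p}(x_j)$, where the outer two points lie in one hull of period $p'$ and the middle one does not.

Now (10) holds at time $j+2pi$. The pullback of $(\alpha,g(e_0))$ to time $j$ has order zero and lies in $Q_+$. Lemma 4 gives $|E_j|_{Q_+}\le C$.

Finally, $I^*$ is a pullback of $Q_\pm$, and also of each nice level between $Q$ and $Q'$. By (6), its depth is at most $(3\Delta+1)p'$. Its order over the level from which we start is bounded, because boundedly many levels separate that level from $T$.

Pull $I^*$ back by a further $2p'$ steps. This adds at most $2b$ to the order. The chain meets $X$ only in the corresponding parts of the decomposition of period $p'$, so the resulting interval lies in $Q'$.

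Lemma 4 now proves $(**)$, both for $Q$ and for the nice levels that follow it. ∎

## 5. Proof of the theorem

The assertions about dilatation follow from Lemma 6, since every branch below comes from a good chain and a definite $\theta$.

Each boundary curve below is a bounded-degree lift of a hyperbolic circle. That circle has a collar of definite modulus on both sides, free of critical values, over which the lift has bounded dilatation. So the domains are uniform quasidiscs. It remains to construct them and bound the moduli.

### Case (A)

Let $T$ be the level of period $p$. For a domain $B\supset Z_0$, let $\Phi(B)$ be its pullback by $f^p$.

First suppose that $|T|/|Z_0|$ is large. For an interval $Z_0\subset A\subset T$, let $A'$ be its pullback by $f^p$. Apply (3) to $f^{p-1}$, which maps $Z_1$ onto $Z_0$, and then take the root at $c$. This gives
$$|A'|\le C\big(|A|/|Z_0|\big)^{1/\ell}|Z_0|.$$
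In particular $|J|\le C|Z_0|$.

Take $A=(c-R|Z_0|,c+R|Z_0|)$ and $V=D(A)$. The chain of $A$ is good, uniformly in $R\ge2$. By Lemma 6, $U=\Phi(V)$ has diameter at most $CR^{1/\ell}|Z_0|$. A large universal $R$ proves (A), provided $T$ contains the double of $A$.

So we may assume $|T|\le C|J|$. Put $B=D_{\theta_0/2}(T)$. By Proposition 12 and Lemma 6,
$$\Phi^m(B)\subset D_{\theta_0}(T)\cap D_{1/C}(T^-).$$
The right side has bounded hyperbolic diameter in $B$. Let $B_j$ be the hyperbolic disc in $B$ with centre $c$ and radius $R+j$, where $R$ is now a universal number such that $B_0\supset\Phi^m(B)\cup T^-$.

Let $\Omega$ be the component containing $J$ of
$$\bigcap_{j=0}^{m-1}\Phi^j(B_{j+1}).$$
It is simply connected. We have $\Phi(\Omega)\subset\Phi^j(B_j)$ for $1\le j\le m$. This also holds for $j=0$, since $\Phi^m(B_m)\subset B_0$.

Each annulus $\Phi^j(B_{j+1})\setminus\overline{\Phi^j(B_j)}$ has definite modulus. Hence $\operatorname{dist}(\Phi\Omega,\partial\Omega)\ge\operatorname{diam}(\Phi\Omega)/C$. So $\Phi(\Omega)$ has bounded hyperbolic diameter $R'$ in $\Omega$.

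Let $V$ be the hyperbolic disc in $\Omega$ with centre $c$ and radius $R'+1$, and let $U=\Phi(V)\subset\Phi(\Omega)$. Then $V\setminus\overline U$ has definite modulus, $J\subset U$, and $\operatorname{diam}V\le C|T|\le C|J|$. ∎

### Case (B)

Fix a large $k$, and consider pullbacks $W$ of the round disc $D(I_k)$ along points $x\in X$. Let $\mathcal L_i(x)$ be the landing domain of $x$ to $I_i$.

**Deep pullbacks are small.** By Proposition 12 and Lemma 6, for each definite $\theta$ there is a bounded $\nu$ with the following property. The pullback of $D_\theta(I_i)$ along at least $\nu$ returns lies in $D_{\theta_0}(I_i)$. Also, $D_{\theta_0}(I_i)$ pulls back by $f^{p_i}$ into $D_{\theta_0/C}(I_{i+1})$.

Define
$$s_k=\nu\hat r_k,\qquad s_{i+1}=s_i+p_i+\nu\hat r_{i+1}.$$
By induction on $i\ge k$, we have $W\subset D_{\theta_0}(I_i)$ whenever $x\in I_i$ and the depth is at least $s_i$. Since $s_i\le C\hat r_i$, one more pullback along a landing chain shows that $W\subset D_{1/C}(\mathcal L_i(x))$ for every $x$, once the depth is at least $C\hat r_i$.

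By Lemma 3, $\mathcal L_{i+1}(x)$ has bounded hyperbolic length in $\mathcal L_i(x)$. Thus $|\mathcal L_{i+l}(x)|/\operatorname{dist}(x,\partial\mathcal L_i(x))$ decays exponentially in $l$. So there is a universal $l$ such that, for $i\ge k$,
$$\operatorname{depth}W\ge r_{i+l}\implies W\subset\big\{z:|z-x|<\tfrac12\operatorname{dist}(x,\partial\mathcal L_i(x))\big\}.\tag{11}$$
The round discs on distinct landing domains to $I_i$ are disjoint.

**The Markov property.** Put $n=k+2l+2$. Let $\mathbf I$ be the pullback of $D(I_k)$ with real trace $I_{n-1}$. Its depth $q$ is at least $r_{k+2l}$.

Let $W$ and $W'$ be pullbacks of $\mathbf I$ by $f^s$ and $f^{s'}$, along $x$ and $x'$, whose closures meet. If $s=s'$ they coincide, because $\partial\mathbf I$ contains no critical value. Suppose $s<s'$.

Apply (11) with $i=k+l$ to $\mathbf I$ and to $f^s(W')$. Their closures meet, so $f^s(x')\in I_{k+l}$. Also $f^{s'}(x')\in I_{k+l}$. Therefore $s'-s\ge r_{k+l}$.

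Now apply (11) with $i=k$ to $f^{s+q}(W')$, which has depth $s'-s$. Its closure meets $\overline{D(I_k)}$. So it lies in $D(I_k)$, surrounded there by an annulus of modulus $\frac1{2\pi}\log2$.

It follows that $W'\Subset W$. If $W$ is a pullback of bounded order, then
$$\operatorname{mod}(W\setminus\overline{W'})\ge1/C,\tag{12}$$
because $f^{s+q}:W\to D(I_k)$ has bounded degree and dilatation.

**The box mapping.** Each real pullback of $I_{n-1}$ is the real trace of the corresponding pullback of $\mathbf I$. We have shown that these complex pieces are nested or disjoint exactly as their traces are.

Let $\mathcal V$ consist of the pieces over the components of $\hat I_n$. Let $\mathcal U$ consist of those over the return domains to $\hat I_n$ that meet $X$. These are pullbacks of bounded order, and they form a box mapping. A first return chain to $\hat I_n$ can be critical only at its start, so each branch has at most one critical point.

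By (12), the components of $\mathcal V$ are $\rho$-nice. Applying (12) to the pieces over $I_n^-\subset I_n\subset I_n^+$, and to their pullbacks along landing chains, shows that they are $\rho$-free. ∎

**Remark.** In case (B), §§4–5 use only a nest with $|I_n^-|_{I_n}\le C$. For the maps considered in [CST], the enhanced nest is such a nest by [CST, Lemma 2.3 and Theorem 3.1]. So the conclusion also holds for that nest.
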